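\documentclass[12pt]{article}
\usepackage{amssymb,amsthm}
\usepackage[leqno]{amsmath}
\newcommand\bR{{\mathbb R}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cG{{\mathcal G}}
\newcommand\dist{\operatorname{dist}}
\newcommand\length{\operatorname{length}}
\newcommand\supp{\operatorname{supp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Sharp regularity of shortest curves in a degenerating magnetic field:
sub-Riemannian structures of corank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every length minimizer of a $C^\infty$ sub-Riemannian structure
of corank one is continuously differentiable. This settles the $C^1$ regularity
problem for all three-dimensional sub-Riemannian manifolds. More precisely, in
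any dimension and any step, minimizers are $C^{1,1/3}$ in the interior and
$C^{1,1/4}$ up to the endpoints, and the exponent $1/3$ is optimal already in
$\bR^3$. The $C^{1,1/4}$ estimate also holds for abelian connections of any
corank, and thus in all metabelian Carnot groups.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
\setcounter{subsection}{-1}
\subsection{Preface}

Let $\Delta$ be a $C^\infty$ bracket generating distribution on a manifold and
$g$ a $C^\infty$ metric on $\Delta$. A \emph{minimizer} is a horizontal curve,
parametrized by arc length, which realizes the distance between its endpoints.
It is Lipschitz by definition. How much more regular it must be is one of the
basic problems of the subject, see \cite[Problem 10.1]{Mo2} and \cite{Ag}. The
difficulty comes from abnormal minimizers, the first of which was found by
Montgomery \cite{Mo1} over the zero line of a planar magnetic field.

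In general, minimizers have no corners \cite{LM,HL}, at each point one of their
tangents is a line \cite{MPV}, and their velocity is H\"older in the $L^p$
sense with an exponent depending on the step \cite{LZ}. None of this makes the
velocity continuous. Continuity is known in rank two and step at most four
\cite{BCJPS}, for \emph{analytic} structures in dimension three \cite{BFPR},
and for \emph{analytic} equiregular metabelian structures of rank two
\cite{LPS}. The last two results are the closest to ours. They rest on the
semianalyticity of minimizers, which has no counterpart for smooth
coefficients.

In the opposite direction, there is a minimizer in $\bR^3$ which is $C^2$ but
not $C^3$ \cite{CJM}, regularity can be lost at an interior point \cite{RSS},
and there are rank two structures on $\bR^4$ with minimizers whose velocity is
only H\"older continuous \cite{CLN}. To our knowledge the $C^1$ question was
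open for smooth structures in dimension three. We answer it in corank one and
any dimension, and find the exact interior modulus of continuity.

Our argument has a parallel in Ivrii's analysis \cite{Iv} of a magnetic field
degenerating along a curve. There the order of degeneration selects a
homogeneous pilot-model, which has a short closed orbit and dictates the scale
of the problem. For us a short loop is a device which returns the magnetic
flux lost when a curve is shortened, and the ball--box theorem tells its price. The
stronger the degeneration, the higher this price, but also the smaller the lost
flux. We show that the second effect wins, uniformly in the order. The spectral
theorems of \cite{Iv} are not used.

\subsection{Assumptions and notations}

The problem is local. In suitable coordinates $(x,z)\in\bR^n\times\bR^d$ the
distribution consists of the values of the vector fields
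\begin{equation}
X_\xi=\xi\cdot\partial_x+\bigl(A(x,z)\xi\bigr)\cdot\partial_z,\quad \xi\in\bR^n;
\qquad [X_\xi,X_\eta]=B(\xi,\eta)\cdot\partial_z .
\label{0-1}
\end{equation}
We call the $\bR^d$-valued two-form $B$ the \emph{magnetic field}; $B_q$ is its
value at a point $q$. The metric is an arbitrary smooth positive definite form
$g(x,z)$ on $\bR^n$. We consider two cases:
\[
\text{(I)}\quad d=1;\qquad\qquad\text{(II)}\quad A\text{ does not depend on }z.
\]
In expressions like $X_\xi X_\eta B(\xi',\eta')$ all vectors are held constant
during the differentiation. The Jacobi identity reads
\begin{equation}
\sum_{\rm cyclic}X_\xi B(\eta,\zeta)=
\sum_{\rm cyclic}(\partial_zA\,\xi)\,B(\eta,\zeta),
\label{0-2}
\end{equation}
and the right-hand side is $0$ in case (II).

We fix a minimizer $\gamma=(x,z):[0,T]\to\bR^{n+d}$ inside the chart, with
$T\le1$, and put $u=\dot x$. Constants $C$ may depend on $\gamma$. A function
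\emph{vanishes to order $m$ along $\gamma$} if all its derivatives
$X_{\xi_1}\cdots X_{\xi_j}$, $0\le j<m$, vanish at every point of $\gamma$.

We use two classical facts.

\smallskip\noindent
\emph{Ball--box theorem} \cite{Be}, \cite[Chapter 10]{ABB}. If brackets of
length at most $k$ span the tangent space at $q$, then
$\dist(q',q'')\le C|q'-q''|^{1/k}$ for $q',q''$ near $q$. In privileged
coordinates $y_i$ at $q$, with weights $w_i$, one has
$\dist(q,y)\le C\sum|y_i|^{1/w_i}$ near $q$.

\smallskip\noindent
\emph{Goh condition} \cite[Chapter 12]{ABB}. A minimizer either is normal, and
then $C^\infty$, or carries a nowhere vanishing covector which annihilates
$\Delta+[\Delta,\Delta]$.

\smallskip
In case (I) we may therefore assume that $B=0$ on $\gamma$. Since
$[X_\xi,\phi\,\partial_z]=(X_\xi\phi-\phi\,\partial_zA\,\xi)\partial_z$, there
is a largest $m\ge1$ such that $B$ vanishes to order $m$ along $\gamma$, and
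brackets of length at most $m+2$ span the tangent space at some point
$\gamma(t_*)$. We call this $m$ the \emph{order of degeneration}.

\subsection{Results}

\begin{theorem}\label{thm-1}
Let $\gamma$ be a minimizer, defined on $[0,T]$, of a $C^\infty$
sub-Riemannian structure of corank one. Then

\smallskip\noindent
(i) $\gamma\in C^{1,1/4}([0,T])$;

\smallskip\noindent
(ii) $\gamma\in C^{1,1/3}$ on every compact subinterval of $(0,T)$.
\end{theorem}

\begin{theorem}\label{thm-2}
Let $\varpi(r)>0$ and $\varpi(r)=o(r^{1/3})$ as $r\to+0$. There are a
$C^\infty$ structure of rank two and step at most five on $\bR^3$, a minimizer
$\gamma$ of it, and times $s_n\ne s_n'$ tending to the same interior time, such
that
\[
|\dot\gamma(s_n)-\dot\gamma(s_n')|\big/\varpi(|s_n-s_n'|)\to\infty .
\]
\end{theorem}

Taking products with Euclidean spaces we see that Theorem \ref{thm-1}(ii) is
sharp in every dimension $\ge3$.

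\begin{theorem}\label{thm-3}
In case (II), for any rank and corank, every minimizer is $C^{1,1/4}$ up to its
endpoints. In particular this holds in every Carnot group whose commutator
subgroup is abelian.
\end{theorem}

\begin{remark}
Shortening a curve and then correcting its endpoint is the method of
\cite{LM,HL}, and the mean square oscillation of $u$ is the excess of
\cite{MPV}. What we add are the estimates of the lost flux, Propositions
\ref{prop-chord}, \ref{prop-tele} and \ref{prop-flux}. The last one is a cubic
commutator estimate in the spirit of \cite{CET}. The proof of Theorem
\ref{thm-2} uses the way backward motion is controlled in \cite{LS}, and the
calibration of \cite{MM}.
\end{remark}

\subsection{Plan}

In Section 1 we compute the flux lost along a chord and the price of returning
it. Section 2 gives the exponent $1/4$ and Section 3 the exponent $1/3$. The
critical case is the weakest degeneration $m=1$, where chords have to be
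replaced by a smoothing of the whole curve. Section 4 contains the example, and
Section 5 treats case (II).

\section{Shortcuts and closed orbits}

\subsection{Pilot-model}

Consider the planar magnetic potential $\mu x_1^\nu\,dx_2/\nu$; its field
vanishes to order $m=\nu-1$ on the $x_2$-axis. By \cite[Propositions 1.4 and
1.8]{Iv} a unit speed particle has a closed orbit of length
$\asymp\mu^{-1/\nu}$. Under dilations its length is homogeneous of degree $1$
and its flux $\oint x_1^\nu\,dx_2/\nu$ of degree $\nu+1$. As the action is
stationary, the flux is not zero. Dilating the orbit and choosing its
orientation, we get any flux $E$ for the length $C|E|^{1/(m+2)}$. In the
general case the ball--box theorem provides a substitute for this loop.

\subsection{General case. Price of a correction}

Let $\delta:[0,T]\to\bR^n$ be uniformly small, with $|\dot\delta|\le C$ and
$\delta(0)=0$. For $|s|\le1$ let $\gamma_s=(x_s,z_s)$ be the horizontal lift of
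$x_s=x+s\delta$ issued from $\gamma(0)$. Write
$\partial_s\gamma_s=X_\delta+\zeta_s\cdot\partial_z$. Differentiating
$\dot z_s=A(\gamma_s)\dot x_s$ in $s$ gives
$\dot\zeta_s=B_{\gamma_s}(\delta,\dot x_s)+(\partial_zA\,\dot x_s)\zeta_s$.
Hence
\begin{equation}
\zeta_s(t)=\int_0^tJ_s(t',t)\,B_{\gamma_s}(\delta,\dot x_s)\,dt',\qquad
J_s(t',t)=\exp\int_{t'}^t\partial_zA(\gamma_s)\dot x_s ,
\label{1-1}
\end{equation}
with $J_s=1$ in case (II). By Gronwall's inequality
\begin{equation}
\begin{gathered}
|\gamma_s(t)-\exp(sX_{\delta(t)})\gamma(t)|\le
C|s|\sup_{|s'|\le|s|}\|\zeta_{s'}\|_\infty,\\
|\gamma_s(t)-\gamma(t)|\le C\bigl(|\delta(t)|+\|\delta\|_1\bigr).
\end{gathered}
\label{1-2}
\end{equation}

Suppose also that $\delta(T)=0$. We say that $\delta$ \emph{has price $b$} if
\[
T=\dist(\gamma(0),\gamma(T))\le\length(\gamma_1)+b .
\]

\begin{proposition}\label{prop-price}
(i) In case (I), $\delta$ has price $C|z_1(T)-z(T)|^{1/(m+2)}$.

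\smallskip\noindent
(ii) In both cases, if $\delta$ has price $b$ then, with $g$ evaluated on
$\gamma$,
\begin{equation}
-\int g(u,\dot\delta)\,dt-\frac12\int g(\dot\delta,\dot\delta)\,dt\le
b+C\|\delta\|_1 .
\label{1-3}
\end{equation}
\end{proposition}

\begin{proof}
(i) Let $e=|z_1(T)-z(T)|$. The lift of $x+\delta$ which ends at $\gamma(T)$
stays within $Ce$ of $\gamma_1$. Follow $\gamma_1$ up to the time $t_*$, pass
to this second lift by a path of length $Ce^{1/(m+2)}$, and follow it to the
end. Changing the lift alters the length by $O(e)$.

(ii) By (\ref{1-2}), $\length(\gamma_1)\le\int|u+\dot\delta|_g\,dt+
C\|\delta\|_1$. Use $|\xi|_g\le\frac12(1+|\xi|_g^2)$ and $|u|_g=1$.
\end{proof}

The \emph{chord} over $[t_0,t_0+r]$ is the variation with
$\dot\delta=\bar u-u$ on this interval, $\bar u$ being the mean value of $u$,
and $\delta=0$ elsewhere. Freezing $g$ at $\gamma(t_0)$ in (\ref{1-3}) we see
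that, if the chord has price $b$,
\begin{equation}
\frac1r\int_{t_0}^{t_0+r}|u-\bar u|^2dt\le C\Bigl(r+\frac br\Bigr).
\label{1-4}
\end{equation}
For $0\le\alpha\le\frac13$ and $M\ge1$ let $H(\alpha,M)$ be the statement
\[
|u(t)-u(t')|\le M|t-t'|^\alpha\qquad\forall t,t'\in[0,T].
\]
Clearly $H(0,C)$ holds. By (\ref{1-4}) and Campanato's criterion,
\begin{equation}
\text{if all short chords have price }K^2r^{1+2\alpha},\text{ then }
H(\alpha,CK)\text{ holds,}
\label{1-5}
\end{equation}
with $C$ independent of $K\ge1$ and $\alpha\in[\frac16,\frac13]$.

\begin{remark}\label{rem-iter}
Let $\alpha\mapsto\alpha'$ be an increasing affine contraction with fixed point
$\alpha_*$. Suppose that $H(\alpha,M)$ implies $H(\alpha',CM^{1/2})$ for
$0\le\alpha\le\alpha_*$, with a fixed $C$. Iterating from $H(0,C)$ we get
bounded constants, and so $H(\alpha_*,C')$ holds.
\end{remark}

\subsection{Flux lost along a chord}

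For $t=t_0+\rho$, $0<\rho\le r$, put $v=x(t)-x(t_0)$ and
$\sigma(s)=\exp(sX_v)\gamma(t_0)$, $0\le s\le1$. Define $E(t)$ by
$\sigma(1)=(x(t),z(t)+E(t))$. For the chord, $z_1(T)-z(T)$ is
$O(|E(t_0+r)|)$, and it equals $E(t_0+r)$ in case (II).

As $t$ varies, the segment $s\mapsto x(t_0)+sv$ has the variation field
$su(t)$. So (\ref{1-1}), applied to $\sigma$, gives almost everywhere
\begin{equation}
\dot E=\int_0^1s\bigl(1+O(\rho)\bigr)B_{\sigma(s)}(u(t),v)\,ds+O(|E|).
\label{1-6}
\end{equation}
Both $O$-terms are absent in case (II).

Let a smooth function $\phi$ vanish to order $k$ along $\gamma$. The
derivatives of $\phi(\sigma(s))$ of order less than $k$ vanish at $s=0$ and are
$O(|E|)$ at $s=1$. Two-point Hermite interpolation gives
\begin{equation}
\phi(\sigma(s))=\frac{s^k(s-1)^k}{(2k)!}X_v^{2k}\phi(\gamma(t))+
O\bigl(\rho^{2k+1}+|E(t)|\bigr),
\label{1-7}
\end{equation}
where $|E|$ can be omitted if $\phi$ does not depend on $z$. Thus the order of
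vanishing \emph{doubles} on chords. This is why our exponents do not depend on
the step.

\begin{proposition}\label{prop-chord}
Let $\lambda$ be a unit covector on $\bR^d$ ($\lambda=1$ in case (I)), let
$\beta=\lambda B$ vanish to order $m\ge0$ along $\gamma$, and assume
$H(\alpha,M)$. Put
\[
a_t(\eta)=\bigl(X_{u(t)}^{2m}\beta\bigr)_{\gamma(t)}(u(t),\eta).
\]
Then, on $[t_0,t_0+r]$ and with constants independent of $\alpha$ and $M$,

\smallskip\noindent
(i) $|\lambda E|\le Cr^{2m+2}\min(1,Mr^\alpha)$;

\smallskip\noindent
(ii) if $|a_t(u(t'))|\le CM^2|t-t'|^{2\alpha}$ for all $t,t'$, then
$|\lambda E|\le CM^2r^{2m+2+2\alpha}$;

\smallskip\noindent
(iii) if $m=0$ and $a_t=0$ for almost all $t$, then $|\lambda E|\le Cr^3$.
\end{proposition}

\begin{proof}
By (\ref{1-6}) and (\ref{1-7}), with $u=u(t)$,
\[
|\lambda\dot E|\le C\bigl|(X_v^{2m}\beta)_{\gamma(t)}(u,v)\bigr|+
C\rho^{2m+1}|u\wedge v|+C|\lambda E| .
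\]
Both $|v-\rho u|$ and $|u\wedge v|$ are at most $C\rho\min(1,M\rho^\alpha)$.
With Gronwall's inequality this gives (i) and (iii). For (ii), replace $X_v$ by
$\rho X_u$. The error is $O(M^2\rho^{2m+1+2\alpha})$, and what remains is
$\rho^{2m}a_t(v)=\rho^{2m}\int_{t_0}^ta_t(u(t'))\,dt'$.
\end{proof}

\section{Continuity of the velocity}

\subsection{A cancellation}

\begin{proposition}\label{prop-tele}
Let $\beta=\lambda B$ vanish on $\gamma$ and assume $H(\alpha,M)$. Then
$|\lambda E|\le CM^2r^{4+2\alpha}$.
\end{proposition}

\begin{proof}
For $\alpha=0$ this is Proposition \ref{prop-chord}(i). Let $\alpha>0$, so that
$u$ is continuous. We check the hypothesis of Proposition \ref{prop-chord}(ii)
with $m=1$. Differentiating along $\gamma$ we get $X_{u(t)}\beta=0$ at
$\gamma(t)$ for all $t$. Fix $t$ and put $u=u(t)$. By (\ref{0-2}) the form
$S(\xi,\eta)=(X_\xi\beta)_{\gamma(t)}(u,\eta)$ is symmetric.

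Let $w_h=(u(t+h)-u)/h$, so that $|w_h|\le M|h|^{\alpha-1}$. We have
\[
0=(X_{u(t+h)}\beta)_{\gamma(t+h)}=
h\bigl(X_{w_h}\beta+X_u^2\beta\bigr)_{\gamma(t)}+O(M|h|^{1+\alpha}),
\]
and therefore $S(w_h,\eta)+a_t(\eta)=O(M|h|^\alpha|\eta|)$. Take
$\eta=w_{h'}$, exchange $h$ and $h'$, and subtract. By symmetry
\[
|a_t(w_h)-a_t(w_{h'})|\le CM^2|h|^{2\alpha-1}\qquad
\text{if }|h|\le|h'|\le2|h| .
\]
For $|h|\ge T/4$ we have $|a_t(w_h)|\le C$. Any smaller $h$ is joined to this
range by doublings, after one change of sign if necessary, without leaving
$[0,T]$. Since $2\alpha-1\le-\frac13$, the sum is geometric and
$|a_t(w_h)|\le CM^2|h|^{2\alpha-1}$. Finally $a_t(u(t+h))=h\,a_t(w_h)$, because
$a_t(u)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-1}(i)}

If $m\ge2$, chords have price $Cr^{(2m+2)/(m+2)}\le Cr^{3/2}$, and (\ref{1-5})
gives $H(\frac14,C)$. If $m=1$ and $H(\alpha,M)$ holds, chords have price
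$CM^{2/3}r^{(4+2\alpha)/3}$. Then (\ref{1-5}) gives
$H\bigl(\frac{1+2\alpha}6,CM^{1/3}\bigr)$, and Remark \ref{rem-iter} applies
with $\alpha_*=\frac14$. Since $\dot z=Au$, the whole velocity is as regular as
$u$. \qed

\section{Sharp estimates}

Here we prove Theorem \ref{thm-1}(ii). We are in case (I) and already know that
$u$ is continuous. Note that $X_\xi X_\eta=X_\eta X_\xi$ at the points of
$\gamma$, because $B=0$ there.

\subsection{Strong degeneration}

\begin{proposition}\label{prop-strong}
If $m\ge2$ then $H(\frac13,C)$ holds.
\end{proposition}

\begin{proof}
(i) Let $m\ge3$. Under $H(\alpha,M)$ chords have price
$C(Mr^{2m+2+\alpha})^{1/(m+2)}\le CM^{1/5}r^{1+(3+\alpha)/5}$. Apply
(\ref{1-5}) and Remark \ref{rem-iter} with $\alpha'=(3+\alpha)/10$.

Now let $m=2$, and put
\[
S_t(\xi,\xi',\eta)=(X_\xi X_{\xi'}B)_{\gamma(t)}(u(t),\eta).
\]
Along $\gamma$ we have $X_\xi X_uB=X_uX_\xi B=0$. Applying $X_\xi$ to
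(\ref{0-2}) we find that $S_t$ is totally symmetric. There are two
possibilities.

\smallskip\noindent
(ii) Suppose that $S_t(\xi,\xi,\xi)\ne0$ for some $\xi$ and all $t$ in some
interval. We show that corrections are then cheaper; this is the mechanism of
the higher order Goh conditions \cite{BMS}. Fix two disjoint closed
subintervals. Let $\varphi\ge0$ be a smooth bump in one of them, and take
$\delta=\varphi\xi$. By (\ref{1-2}),
\[
B_{\gamma_s}=\tfrac12s^2\varphi^2(X_\xi^2B)_\gamma+
O\Bigl(|s|^3+|s|\sup_{|s'|\le|s|}\|\zeta_{s'}\|_\infty\Bigr).
\]
Then (\ref{1-1}) gives first $\zeta_s=O(s^2)$, and next
$z_s-z=\kappa s^3+O(s^4)$ at the right end of the subinterval, with
$\kappa\ne0$. So any small vertical displacement $e$ of this end is obtained
for an extra length $C|e|^{1/3}$, the other end being fixed. Reversing time,
the same holds for the left end.

A short chord misses one of the two subintervals. We use that subinterval to
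pass from one lift to the other in the proof of Proposition
\ref{prop-price}(i). As $E=O(r^6)$, chords have price $Cr^2$, which is more
than (\ref{1-5}) requires.

\smallskip\noindent
(iii) Suppose that $S_t=0$ for all $t$. We claim that $a_t=0$. First, if $\phi$
vanishes to order $k\le3$ along an arc of $\gamma$, then on this arc
\begin{equation}
X_{u}^j\phi=0\qquad\text{for }j<2k .
\label{3-1}
\end{equation}
Indeed $E=O(\rho^6)$, so $\phi(\sigma(s))=O(\rho^{2k})$ on $[0,1]$ by
(\ref{1-7}). Hence the Taylor coefficients $X_v^j\phi(\gamma(t_0))$, $j<2k$,
are $O(\rho^{2k})$. Divide by $\rho^j$ and let $\rho\to0$.

Consider the linear maps
$\Lambda_q:\xi\mapsto\bigl((X_{e_i}X_{e_j}B)_q(\xi,e_l)\bigr)_{i,j,l}$, where
$e_i$ is the standard basis. By assumption $u(t)\in\ker\Lambda_{\gamma(t)}$.
The rank of $\Lambda_{\gamma(t)}$ is locally constant on an open dense set of
times. Near $\gamma(t)$, for such a time $t$, let $\Pi(q)$ be the spectral
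projector of $\Lambda_q^*\Lambda_q$ for the eigenvalues close to $0$. It is
smooth, and on $\gamma$ it projects onto the kernel. Thus
$\tilde B=B(\Pi\,\cdot,\cdot)$ vanishes to order $3$ along an arc. By
(\ref{3-1}) for $\tilde B$ and for $B$, and by the Leibniz rule,
\[
0=X_u^4\tilde B=(X_u^4B)(\Pi\,\cdot,\cdot)
\]
on this arc. As $\Pi u=u$, we get $a_t=0$ on a dense set, and hence everywhere.

By Proposition \ref{prop-chord}(ii), under $H(\alpha,M)$ chords have price
$CM^{1/2}r^{(3+\alpha)/2}$. Apply (\ref{1-5}) and Remark \ref{rem-iter} with
$\alpha'=(1+\alpha)/4$.
\end{proof}

\subsection{Weak degeneration. I. Flux}

Let $m=1$. Let $I\subset[0,T]$ be an interval, and let $I'$ be obtained by
removing a piece of length $\varrho$ from each of its ends. Let
$r\le c\varrho$, where $c\le\frac1{10}$ is a small constant. Put
\[
\omega(r;I)=\sup_{0<h\le r}\|u(\cdot+h)-u\|_{L^3(I\cap(I-h))},\qquad
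D^2f=f(\cdot+r)-2f+f(\cdot-r),
\]
and $D^4=(D^2)^2$. Take $0\le\chi\le1$ equal to $1$ on $I'$, supported in its
$\varrho/2$-vicinity, with $|\dot\chi|\le C/\varrho$. On the $r$-vicinity of
$\supp\chi$ define
\[
\theta(t)=r+\sum_{|j|\le2}|u(t+jr)-u(t)|+
\frac1r\int_{-2r}^{2r}|u(t+h)-u(t)|\,dh,
\]
and put $\theta=0$ elsewhere. Then $\Theta=\|\theta\|_3\le C(r+\omega(r;I))$.
We use the variation
\begin{equation}
\delta=-\epsilon\chi D^4x,\qquad |\delta|\le Cr\theta,\qquad
|\dot\delta|\le C\theta,
\label{3-2}
\end{equation}
where $\epsilon\in(0,1]$ will depend only on $g$. Constants below do not depend
on $I$, $\varrho$ or $r$.

\begin{proposition}\label{prop-flux}
For the variation $(\ref{3-2})$, $|z_1(T)-z(T)|\le C\varrho^{-1}r^3\Theta^3$.
\end{proposition}

\begin{proof}
(i) Fix $t\in\supp\chi$ and put $u=u(t)$; all derivatives of $B$ are taken at
$\gamma(t)$. For $|j|\le2$ write $x(t+jr)-x(t)=jru+y_j$, so that
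$y_j=O(r\theta)$. By Proposition \ref{prop-chord}(i), applied in either
direction of time,
\[
\gamma(t+jr)=\exp(X_{jru+y_j})\gamma(t)+O(r^4).
\]
Expand $B_{\gamma(t+jr)}=0$ to third order. Since $X_uB=0$ and $\theta\ge r$,
\begin{equation}
X_{y_j}B+jr\,X_uX_{y_j}B+\tfrac12j^2r^2X_u^2B+\tfrac16j^3r^3X_u^3B=
O(r^2\theta^2).
\label{3-3}
\end{equation}
Introduce the third differences
\[
p=p(t)=x(t+2r)-3x(t+r)+3x(t)-x(t-r),\qquad p_-=p(t-r).
\]
They are $O(r\theta)$, and $q=D^4x$ equals $p-p_-$. Taking (\ref{3-3}) with
$j=1$, then its third differences in $j$, and then its fourth difference, we
obtain
\begin{gather}
X_{y_1}B+\tfrac12r^2X_u^2B=O(r^2\theta),\qquad
|X_pB|+|X_{p_-}B|=O(r^2\theta),\label{3-4}\\
X_qB+2r\,X_uX_{p+p_-}B=O(r^2\theta^2).\label{3-5}
\end{gather}

Put $R_t(\xi,\eta)=X_uX_\xi B(\eta,u)$. Applying $X_u$ to (\ref{0-2}) we get
\[
R_t(\xi,\eta)-R_t(\eta,\xi)=-X_u^2B(\xi,\eta).
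\]
By (\ref{3-4}) and (\ref{0-2}),
\begin{align*}
\tfrac12r^2X_u^2B(p,p_-)&=-X_{y_1}B(p,p_-)+O(r^4\theta^3)\\
&=X_pB(p_-,y_1)+X_{p_-}B(y_1,p)+O(r^4\theta^3)=O(r^4\theta^3).
\end{align*}
So $R_t(p,p_-)-R_t(p_-,p)=O(r^2\theta^3)$, and (\ref{3-5}) yields
\begin{equation}
X_qB(q,u)=-2r\bigl(R_t(p,p)-R_t(p_-,p_-)\bigr)+O(r^3\theta^3).
\label{3-6}
\end{equation}

\smallskip\noindent
(ii) By (\ref{1-2}), $|B_{\gamma_s}|\le C(|\delta|+\|\delta\|_1)$. Hence
$\|\zeta_s\|_\infty\le C\|\delta\|_2^2\le Cr^2\Theta^2$, and by (\ref{1-2})
again
\[
B_{\gamma_s(t)}=sX_\delta B+O(r^2\theta^2+r^2\Theta^2).
\]
Further, $X_\delta B=O(r^2\theta)$ by (\ref{3-4}), and
$J_s(t,T)=J(t)+O(\Theta)$, where $J(t)=J_0(t,T)$ is Lipschitz. Integrating
(\ref{1-1}) over $s\in[0,1]$ and using H\"older's inequality,
\[
z_1(T)-z(T)=\frac{\epsilon^2}2\int J\chi^2\,X_qB(q,u)\,dt+O(r^3\Theta^3).
\]
Insert (\ref{3-6}) and shift $t$ by $r$ in the term containing $p_-$. Modulo
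$O(r^3\Theta^3)$ the last integral becomes
\[
2r\int\bigl((J\chi^2R)_{t+r}-(J\chi^2R)_t\bigr)\bigl(p(t),p(t)\bigr)\,dt .
\]
The difference of the two forms is $O(\varrho^{-1}\theta)$ and $p=O(r\theta)$,
which ends the proof.
\end{proof}

\begin{proposition}\label{prop-energy}
$\|D^2u\|_{L^2(I')}^2\le C\varrho^{-1}r\bigl(r+\omega(r;I)\bigr)$.
\end{proposition}

\begin{proof}
By Propositions \ref{prop-price}(i) and \ref{prop-flux} the right-hand side of
(\ref{1-3}) is $O(\varrho^{-1}r\Theta)$. We have
$\dot\delta=-\epsilon D^2(\chi D^2u)+O(\varrho^{-1}r\theta)$. Since $D^2$ is
symmetric and $g(\gamma(t))$ is Lipschitz,
\begin{align*}
-\int g(u,\dot\delta)\,dt&=\epsilon\int\chi\,g(D^2u,D^2u)\,dt+
O(\varrho^{-1}r\Theta),\\
\int g(\dot\delta,\dot\delta)\,dt&\le C\epsilon^2\int\chi|D^2u|^2dt+
C\varrho^{-1}r\Theta .
\end{align*}
It remains to fix a small $\epsilon$.
\end{proof}

\subsection{Weak degeneration. II. Iteration}

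We need a standard Besov embedding with uniform constants, so we recall its
proof. Suppose that $\|D^2u\|_{L^2(I')}\le Nr^s$ for all $r\le c\varrho$. Let
$\phi$ be an even mollifier supported in $[-1,1]$, and let $\phi_k$ be its
rescaling to the size $h_k=c\varrho2^{-k}$. Then
\[
u=\phi_0*\phi_0*u+\sum_{k\ge0}U_k,\qquad
U_k=(\phi_{k+1}+\phi_k)*(\phi_{k+1}-\phi_k)*u .
\]
The function $(\phi_{k+1}-\phi_k)*u$ is an average of second differences of
$u$. Let $I''$ be $I'$ shortened by $\varrho$ at each end. Young's inequality
gives, for $2\le p\le\infty$,
\[
\|U_k\|_{L^p(I'')}+h_k\|\dot U_k\|_{L^p(I'')}\le CNh_k^{\sigma'},\qquad
\sigma'=s-\tfrac12+\tfrac1p .
\]
If $\sigma'\in[\frac13,\frac23]$, summation of $\min(1,h/h_k)h_k^{\sigma'}$
gives
\begin{equation}
\|u(\cdot+h)-u\|_{L^p(I''\cap(I''-h))}\le C(N+\varrho^{-1})h^{\sigma'} .
\label{3-7}
\end{equation}

Now assume that $\omega(r;I)\le Mr^\sigma$ for all $r\le1$, with $M\ge1$ and
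$0\le\sigma\le\frac23$. By Proposition \ref{prop-energy} we may take
$s=(1+\sigma)/2$ and $N=C(M/\varrho)^{1/2}$. Then (\ref{3-7}) with $p=3$ gives
\[
\omega(r;I'')\le C\varrho^{-1}M^{1/2}\,r^{1/3+\sigma/2}.
\]
Start from $I=[0,T]$ and $\sigma=0$, and make $k$ such steps, the $j$-th with
$\varrho=\varrho_02^{j-k}$. Each end of the interval moves by at most
$4\varrho_0$, and the logarithm of the final constant is at most
\[
C+\sum_{i\ge0}2^{-i}\log(C2^i/\varrho_0),
\]
whatever $k$ is. Letting $k\to\infty$ we get $\omega(r;I)\le C_Ir^{2/3}$ for
every compact $I\subset(0,T)$. One more application of Proposition
\ref{prop-energy} gives $s=\frac56$, and (\ref{3-7}) with $p=\infty$ shows that
$u$ is locally $C^{1/3}$. Together with Proposition \ref{prop-strong} this
proves Theorem \ref{thm-1}(ii). \qed

\section{Optimality of the exponent}

We prove Theorem \ref{thm-2}. The notations of this section are independent of
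the previous ones. The curve will have infinitely many rounded corners, with
angle about $h$ and width about $h^3$. They occur where two branches of the
zero set of the field almost cross.

\subsection{Pilot-model}

For $0\le\rho\le\frac14$ put
\[
c_\rho(\sigma)=\sqrt{\sigma^4+\sigma^2+\rho^2},\qquad
w_\rho=\sigma^2+\tfrac12-c_\rho=
\frac{\frac14-\rho^2}{\sigma^2+\frac12+c_\rho}.
\]
For $\sigma>0$ we have $2\sigma\le c_\rho'\le c_0'$, and
$c_\rho''=(2\sigma^6+3\sigma^4+6\rho^2\sigma^2+\rho^2)c_\rho^{-3}$. For
$|\sigma|\ge1$ we have $w_\rho^{(k)}=O(|\sigma|^{-2-k})$. Therefore
\begin{equation}
0<w_\rho\le\tfrac12,\qquad|w_\rho'|\le|w_0'|,\qquad
|w_\rho''|\le\frac{C\rho^2}{(\sigma^2+\rho^2)^{3/2}}+\frac C{1+\sigma^4}.
\label{4-1}
\end{equation}
If $|\sigma|=\sinh a$, then $w_0=\frac12e^{-2a}$ and $|w_0'|=e^{-2a}/\cosh a$.
So $|w_0'|=W(w_0)$ for an increasing function $W$ on $[0,\frac12]$ with
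\begin{equation}
W(w)\le2w,\qquad W(\tfrac12)=1,\qquad
W'=\frac{2+\tanh a}{\cosh a}\le\sqrt5<\frac94 .
\label{4-2}
\end{equation}
Define $\kappa>0$ by $\kappa^2=\int w_0'^2\,d\sigma=2\int_0^{1/2}W\,dw$. Then
$\kappa^2\le\frac12$.

\subsection{Construction}

For $n\ge1$ let $t_n=2^{-n}$, $\ell_n=2^{-n-4}$ and
$I_n^j=[t_n-j\ell_n,t_n+j\ell_n]$. The \emph{windows} $I_n^4$ are disjoint. For
$j=1,2,3$ fix $\chi_{n,j}\in C_0^\infty(I_n^{j+1})$, with values in $[0,1]$,
equal to $1$ on $I_n^j$.

We fix a small absolute constant $\delta>0$. Then we choose, window after
window and in this order, positive numbers
\[
\varepsilon_n,\qquad\eta_n,\qquad N_n^{-1},\qquad h_n,
\]
each of them small in terms of $n$ and of everything chosen before. Every
smallness requirement below respects this order. Put
\[
\rho_n=N_nh_n^2,\qquad r_n=N_nh_n^3,\qquad U_n=\varepsilon_n^2h_n^3 .
\]
Constants $C$ are absolute, and $C_n$ depend only on $n$. Inside one window we
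drop the index of the parameters other than $\eta_n$, and we put
$\sigma=(t-t_n)/h$.

Define functions of $t$, equal to $0$ outside the windows, by
\[
f=-\varepsilon h^2\chi_{n,1}\,w_\rho(\sigma),\quad
\eta=\eta_n\chi_{n,2}^2,\quad
p=\varepsilon h^2\chi_{n,3}\,(\sigma^2+\tfrac12),\quad c=f+p\ge0 .
\]
On $I_n^3$ we have $c\ge\varepsilon h^2c_\rho$, with equality on $I_n^1$. So on
$I_n^1$ the function $c^2$ is a polynomial in $t$ with coefficients
$O(\varepsilon^2)$. In the rest of the window $f$ and each of its derivatives
are $O(h^4)$ as $h\to0$. We can therefore arrange that $\sqrt\eta$, $p$ and
$c^2$ are $C^\infty$ on $\bR$, that $f\in C^1$, and that $f$, $p$, $\sqrt\eta$
have $C^1$-norms at most $\frac1{10}$.

On $\bR^3\ni(t,x,z)$ take the orthonormal frame
$\partial_t+A\partial_z$, $\partial_x$, where
\[
A=\eta\,(X^3-3c^2X)+(X^2-c^2)^2,\qquad X=x+p .
\]
It is smooth, and of step at most five since $\partial_x^4A=24$. Let $\gamma$
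be a lift of the graph $x=f(t)$, $|t|\le1$, and let $L_0\le3$ be its length.

Since $w_\rho'(\pm\rho)\to\mp2^{-1/2}$ as $\rho\to0$, the slope of $f$ changes
by $\asymp\varepsilon h=\varepsilon N^{-1/3}r^{1/3}$ between $t_n-r$ and
$t_n+r$. As $h_n$ is chosen last, the quotient in Theorem \ref{thm-2} can be
made larger than $n$. It remains to prove that $\gamma$ is a minimizer.

By (\ref{4-1}), the excess length
$G_n=\int_{I_n^4}(\sqrt{1+f'^2}-1)\,dt$ and the second derivative satisfy
\begin{equation}
G_n\le U\bigl(\tfrac12\kappa^2+C_nh^5\bigr)\le U,\qquad
\int_{I_n^4}|f''|^{3/2}dt+r\sup_{I_n^4}|f''|^{3/2}\le CN^{-1/2}.
\label{4-3}
\end{equation}

\subsection{Preliminary estimates}

Put $y=x-f=X-c$ and
\begin{gather*}
\Phi=A+2\eta c^3=\eta y^2(y+3c)+(X^2-c^2)^2,\\
\Psi_1=\eta y^2(|y|+c),\qquad\Psi=\Psi_1+(X^2-c^2)^2 .
\end{gather*}
Let $\omega(s)=(t(s),x(s))$, $0\le s\le L\le3$, be the projection of a unit
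speed horizontal curve with the same endpoints as $\gamma$. The form
$\eta c^3dt$ is exact and $\Phi=0$ on the graph, so
\begin{equation}
\int_\omega\Phi\,dt=0 .
\label{4-4}
\end{equation}
We must show that $L\ge L_0$. Let $Q=\int_\omega\Psi\,ds$, and let $b$ be the
measure of the set $\{\dot t<\frac12\}$. For $\psi(t)\ge0$ supported in
$[-1,1]$,
\begin{equation}
\int_\omega\psi\,|dt|\le\int_\bR\psi+2b\sup\psi,\qquad
\int_\omega\psi\,ds\le2\int_\bR\psi+3b\sup\psi ,
\label{4-5}
\end{equation}
and here only the part of $\{\dot t<\frac12\}$ lying over $\supp\psi$ needs to
be counted.

\smallskip\noindent
\emph{Length.} Let $\tilde f$ equal $f$ in the first $k$ windows and $0$
elsewhere. Let $V(t)=(V_1,V_2)$ be the unit tangent of its graph, and put
\[
\cD=\int_\omega(1-V\cdot\dot\omega)\,ds=\frac12\int_\omega|\dot\omega-V|^2ds,
\qquad\cG=\int_\omega|\tilde f''|\,|y|\,ds .
\]
We have $V\cdot d\omega=\sqrt{1+\tilde f'^2}\,dt+V_2\,d(x-\tilde f)$.
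Integrating by parts, we get the first of the inequalities
\begin{equation}
L-L_0\ge\cD-\cG-\sum_{m>k}G_m,\qquad\cD\ge\frac b4,\qquad
\sup_\omega|x-\tilde f|^2\le C\cD .
\label{4-6}
\end{equation}
The other two follow from the definition of $\cD$. On $I_m^2$ we have
$\Psi\ge\eta_m|y|^3$ and $\Psi\ge\eta_mcy^2$, with $c>0$. So H\"older's
inequality, (\ref{4-3}), (\ref{4-5}) and the choice of $N_m$ give
\begin{equation}
\cG\le K_kQ^{1/2};\qquad
\cG\le\delta Q^{1/3}\quad\text{if }b\le r_m\text{ for all }m\le k .
\label{4-7}
\end{equation}
Here $K_k$ depends only on the first $k$ windows.

\smallskip\noindent
\emph{Flux.} A point of $\omega$ is \emph{deep} in the window $m$ if
$t\in I_m^3$ and $X\le-c$ there. Let $d_m=\varepsilon_mh_m^2D_m\le3$ be the
maximum of $-X$ over such points, or $0$ if there are none. At a deep point
$c_{\rho_m}\le D_m$. Hence $D_m\ge\rho_m$ and
\[
|t-t_m|\le\lambda_m=h_m\min(D_m,D_m^{1/2}),\qquad\Psi_1\le12\eta_md_m^3 .
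\]
Put $\cE_m=\eta_md_m^3\lambda_m$. Since
$\cE_m\le C\eta_m\varepsilon_m^{-1/2}d_m^3$, we can arrange, independently of
$\omega$, that
\begin{equation}
\sum_{m>n}(G_m+\cE_m)\le h_n^{20}\qquad\forall n .
\label{4-8}
\end{equation}

Let $\Xi=10\Psi_1$ at deep points and $\Xi=0$ at the others. Then
\begin{equation}
|\Phi|\le3\Psi,\qquad\Psi\le3\Phi+\Xi,\qquad
\int_\omega\Xi\,ds\le C\sum_m\cE_m+Cb\sup_\omega\Psi .
\label{4-9}
\end{equation}
The second inequality holds because $y\ge-2c$ implies $3(y+3c)\ge|y|+c$. The
third follows from (\ref{4-5}), window by window. By (\ref{4-4}),
$\int_\omega\Phi|dt|\le6b\sup_\omega\Psi$. Finally, $\sqrt\Psi$ is Lipschitz
along $\omega$ with an absolute constant and vanishes at $s=0$. Altogether
\begin{equation}
Q\le C\sum_m\cE_m+Cb\sup_\omega\Psi,\qquad\sup_\omega\Psi\le CQ^{2/3}.
\label{4-10}
\end{equation}

\begin{proposition}
If $\delta Q\le b^3$ then $L\ge L_0$.
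\end{proposition}

\begin{proof}
If $b=0$ then $\cG=0$, and we let $k\to\infty$ in (\ref{4-6}). Otherwise let
$k$ be the number of terms of the decreasing sequence $r_m$ which are $\ge b$.
Then $\cG\le\delta^{2/3}b$ and
$\sum_{m>k}G_m\le b\sum N_m^{-1}\le\delta b$. Apply (\ref{4-6}).
\end{proof}

From now on $b^3<\delta Q$. By (\ref{4-10}), $Q\le C\sum\cE_m$, so there is a
first window $n$ with deep points. We work in this window and take $k=n-1$.
Since $D\ge\rho$, we have $\cE_n\ge\eta_n\varepsilon^3h^{15}\ge h^{16}$. So by
(\ref{4-8})
\begin{equation}
Q\le C\cE_n,\qquad b\le C\cE_n^{1/3},\qquad
b\sup_\omega\Psi\le C\delta^{1/3}\cE_n .
\label{4-11}
\end{equation}
By (\ref{4-7}),
$\cG\le CK_{n-1}\eta_n^{1/2}\varepsilon^{-3/4}\,UD^{3/2}$. Also $h^{20}$ is
negligible in comparison with $UD\ge\varepsilon^2h^5$. In view of (\ref{4-6}),
(\ref{4-8}) and the order in which the parameters are chosen, it suffices to
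prove
\begin{equation}
\cD-G_n\ge C_n^{-1}U\,(D+D^{3/2}).
\label{4-12}
\end{equation}
Note that $V=(1,0)$ in our window.

\subsection{Outer zone}

\begin{proposition}\label{prop-outer}
If $D\ge2$ then $\cD\ge C^{-1}\ell\,UD^{3/2}$. Hence $(\ref{4-12})$ holds for
$D\ge\bar D$, where $\bar D$ depends only on $n$.
\end{proposition}

\begin{proof}
Here $d=\varepsilon\lambda^2$ and $UD^{3/2}=d^2/\lambda$. At the deepest point
$x\le-d$. Let $\Lambda$ be a large absolute constant. If
$\Lambda\lambda\ge\ell$, the claim follows from the last inequality in
(\ref{4-6}).

Otherwise consider the arc of length $\Lambda\lambda$ which starts at the
deepest point. It lies over $I_n^2$. By (\ref{4-11}), $b\le\lambda$, so $t$
increases along the arc by at least $\Lambda\lambda/4$. Suppose that
$x\le-d/2$ on the whole arc. Then $|y|\ge d/4$ there, and
$c\ge\varepsilon(t-t_n)^2$ gives
\[
Q\ge C^{-1}\eta_nd^2\varepsilon\Lambda^3\lambda^3=C^{-1}\Lambda^3\cE_n .
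\]
This contradicts (\ref{4-11}). So $x$ changes by at least $d/2$ along the arc,
and $\cD\ge\frac12\int\dot x^2ds\ge d^2/(8\Lambda\lambda)$.
\end{proof}

\subsection{Inner zone}

\begin{proposition}\label{prop-inner}
Estimate $(\ref{4-12})$ holds for $\rho\le D\le\bar D$.
\end{proposition}

\begin{proof}
Write $o(D)$ for quantities bounded by $C_n(h+N^{-1})D$. Then $h^2=o(D)$, and
$b/h=o(D)$ by (\ref{4-11}). Integrals and norms are taken over the part of
$\omega$ with $t\in I_n^1$, and $\|\cdot\|$ is the norm of $L^2(|d\sigma|)$.
Put
\begin{gather*}
Y=\frac X{\varepsilon h^2},\qquad w=-\frac x{\varepsilon h^2},\qquad
v=(w-w_0)_+=(c_0-Y)_+,\\
F=(Y-c_\rho)^2(Y+2c_\rho).
\end{gather*}

(i) We first show that
\begin{equation}
\|v\|\le2D^{3/2}.
\label{4-13}
\end{equation}
All deep points of our window lie over $I_n^1$. Elsewhere $\Phi\ge-\Xi/3$, and
only windows $m>n$ contribute to $\Xi$ there. By (\ref{4-8}), (\ref{4-9}) and
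(\ref{4-11}) we get $\int\Phi|dt|\le C\delta^{1/3}\cE_n$. Since
$\Phi\ge\eta_n\varepsilon^3h^6F$, it follows that
$\int F|d\sigma|\le C\delta^{1/3}D^4$.

Next, we have pointwise
\begin{equation}
Dv^2\le F+2(D+c_0)^2(D-c_0)_+ .
\label{4-14}
\end{equation}
Indeed, if $c_\rho>D$ the point is not deep, so $Y+2c_\rho\ge D$ and
$F\ge Dv^2$. If $c_\rho\le D$ then $Y\ge-D$, so $v\le D+c_0$. Moreover
$F\ge v^2(3c_0-v)$, because $(Y-c)^2(Y+2c)$ increases with $c$ for
$c\ge\max(Y,0)$. Hence $Dv^2-F\le v^2(D+v-3c_0)$, and (\ref{4-14}) follows.

As $|c_0'|\ge1$, the integral over $\bR$ of the last term in (\ref{4-14}) is at
most $4\int_0^D(D+c)^2(D-c)\,dc=\frac{11}3D^4$. By (\ref{4-5}),
\[
D\|v\|^2\le\bigl(\tfrac{11}3+C\delta^{1/3}\bigr)D^4+D^3\,o(D)\le4D^4 .
\]

\smallskip\noindent
(ii) Extend $W$ by $0$ for $w\le0$ and by $1+\frac94\min(w-\frac12,D)$ for
$w\ge\frac12$. By (\ref{4-2}), $W(w)\le W(w_0)+\frac94v$. So (\ref{4-5}) and
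(\ref{4-13}) give
\begin{equation}
\|W(w)\|\le P+o(D),\qquad P=\kappa+\tfrac92D^{3/2}.
\label{4-15}
\end{equation}

Consider the maximal arc over $I_n^1$ through the deepest point. Since $t$
cannot decrease by more than $b$, it runs from the left end of $I_n^1$ to the
right end. Where $|t-t_n|\ge\ell/2$ we have
$\Psi\ge\frac14\eta_n\varepsilon\ell^2y^2$, while
$Q\le C_n\eta_n\varepsilon^3h^7$. So $|w|\le C_nh^{3/2}$ at some point of the
arc before the deepest point and at some point after it. At the deepest point
itself $w\ge\frac12+D$. Therefore
\begin{equation}
\int W(w)|dw|\ge\kappa^2+2D+\tfrac94D^2-C_nh^3\ge\kappa P+\tfrac78D-o(D).
\label{4-16}
\end{equation}
In the last step we used
$\frac98D+\frac94D^2\ge\frac9{2\sqrt2}D^{3/2}\ge\frac92\kappa D^{3/2}$.

\smallskip\noindent
(iii) For $0\le a\le1$ we have $ds\ge\sqrt{1-a^2}\,|dt|+a|dx|$, and hence
\[
ds-dt\ge a|dx|-\tfrac12(a^2+a^4)|dt| .
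\]
Take $a=\varepsilon h\kappa P^{-1}W(w)$, which is at most $C_nh$. By
(\ref{4-15}) and (\ref{4-16}),
\[
\frac\cD U\ge\frac\kappa P\Bigl(\kappa P+\frac78D\Bigr)-\frac{\kappa^2}2-o(D)
=\frac{\kappa^2}2+\frac{7\kappa}{8P}D-o(D).
\]
Since $P\le C_n$ and $D\le\bar D$, comparison with (\ref{4-3}) gives
(\ref{4-12}).
\end{proof}

Thus $\gamma$ is a minimizer and Theorem \ref{thm-2} is proved. \qed

\section{Generalizations}

\subsection{Several magnetic fields}

We prove Theorem \ref{thm-3}. In case (II) the vertical displacement of a lift
is $\int A$, so the contributions of different modifications simply add up.

Let $N_0$ be the space of covectors $\lambda$ with
$\lambda B_{\gamma}(u,\cdot)=0$ almost everywhere. For $m\ge1$ let $N_m$ consist
of those $\lambda$ for which $\lambda B$ vanishes to order $m$ along $\gamma$.
These spaces decrease, and are eventually $0$ because $\Delta$ is bracket
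generating. Assume $H(\alpha,M)$ with $\alpha\le\frac14$, and consider a short
chord with error $E=E(t_0+r)$. By Proposition \ref{prop-chord}(i),
$|E|\le Cr^2\min(1,Mr^\alpha)$.

\smallskip\noindent
(i) The vectors $\int B_\gamma(\varphi,u)\,dt$, with
$\varphi\in C_0^\infty((0,T),\bR^n)$, span $N_0^\perp$. Fix functions
$\varphi_i$ which give a basis, and a projector $\pi$ onto $N_0^\perp$.
Multiply the $\varphi_i$ by a piecewise linear cut-off equal to $0$ on
$[t_0,t_0+r]$ and to $1$ outside its $r$-vicinity. The basis changes by $O(r)$,
and the norms $\|\dot\varphi_i\|_1$ stay bounded.

Let $F(\tau)$ be the change of $\int A$ under the variation
$\sum\tau_i\varphi_i$. Its second derivatives are bounded uniformly in the
chord. By the inverse function theorem there is $\tau=O(|E|)$ such that
$E'=E+F(\tau)$ satisfies $\pi E'=0$. This variation costs a length $O(r^2)$.

For $\lambda\in N_0$ we have $\lambda F=O(|E|^2)$. For $\lambda\in N_m$,
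$m\ge1$, formula (\ref{1-1}) gives $\lambda F=O(|E|^{m+1})$. The covectors of
$N_0$ separate the points of $\ker\pi$. So Propositions \ref{prop-chord} and
\ref{prop-tele} yield, for unit covectors $\lambda$,
\begin{equation}
\begin{gathered}
|E'|\le Cr^3,\qquad|\lambda E'|\le CM^2r^{4+2\alpha}\quad(\lambda\in N_1),\\
|\lambda E'|\le Cr^{2m+2}\quad(\lambda\in N_m,\ m\ge2).
\end{gathered}
\label{5-1}
\end{equation}

\smallskip\noindent
(ii) Let $V_m(t)\subset\bR^d$ be spanned by the values at $x(t)$ of the
derivatives of $B$ of order at most $m$. For fixed $t$ and $e\in V_m(t)$, and
small $\tau\in\bR$, there is a loop at $x(t)$ with $\oint A=\tau e$ and length
at most $C|\tau|^{1/(m+2)}$. Indeed, pass to the radial gauge at $x(t)$; this
does not change $\oint A$. If $\lambda$ annihilates $V_{j-1}(t)$, then
$\lambda A$ vanishes to order $j+1$ at $x(t)$. So $x-x(t)$ and linear
coordinates adapted to the flag $V_j(t)$, with weights $j+2$, are privileged,
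and the ball--box theorem applies.

We have $\sum_tV_m(t)=N_{m+1}^\perp$. Choose a basis $e_i$ of $\bR^d$ adapted
to the flag $N_1^\perp\subset N_2^\perp\subset\cdots$, where $e_i$ is a
derivative of order $m_i$ of some $B(\xi,\eta)$ at a point $x(t_i)$, and the
$e_i$ with $m_i\le m$ span $N_{m+1}^\perp$. The dual basis satisfies
$\lambda_i\in N_{m_i}$ whenever $m_i\ge1$.

These properties survive small changes of the times $t_i$. So we can fix two
disjoint systems of times, and a short chord misses one of them. At each point
$x(t_i)$ of that system insert a loop with $\oint A=-(\lambda_iE')e_i$. The
curve of step (i) reaches this point along a segment of length $O(r^2)$,
travelled in both directions. The resulting lift ends at $\gamma(T)$.

By (\ref{5-1}) the total length added is at most
\[
Cr^{3/2}+CM^{2/3}r^{(4+2\alpha)/3}\le C'M^{2/3}r^{(4+2\alpha)/3}.
\]
The rest of the lift moves by no more than this order, and so does its length.
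Hence this is a price of the chord, up to a constant factor. By (\ref{1-5}) we
get $H\bigl(\frac{1+2\alpha}6,CM^{1/3}\bigr)$, and Remark \ref{rem-iter} gives
$H(\frac14,C)$.

Finally, let a Carnot group have an abelian commutator subgroup. Use the
coordinates $(x,z)\mapsto\exp(z)\exp(x)$, with $x$ in the first layer and $z$
in the derived algebra. Translations in $z$ are left translations, so they
preserve $\Delta$, and we are in case (II). \qed

\subsection{Remarks on what remains}

For $m\ge2$, Proposition \ref{prop-strong} gives the exponent $1/3$ up to the
endpoints. For $m=1$ we have proved only $1/4$ at the endpoints, because the
cancellation in Proposition \ref{prop-flux} needs room on both sides.

The structure of Section 4 belongs to both cases (I) and (II). So the best
exponent in Theorem \ref{thm-3} lies in $[\frac14,\frac13]$. We have not
determined it for $d\ge2$.

\end{document}
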